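\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
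\newcommand{\qea}{q_{\mathrm{EA}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Full RSB for discrete vector spin glasses]{Full replica symmetry breaking for discrete vector spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The free energy of a convex mean-field spin glass with vector spins is given by a Parisi formula whose order parameter is a monotone path of matrices. In 1985, Gardner predicted for the Ising $p$-spin model, and Gross, Kanter and Sompolinsky predicted for the Potts spin glass, that the order parameter acquires a continuum of levels at low temperature. Recent proofs of this phenomenon for Ising spins rely on the Parisi equation being one-dimensional.

We prove that the phenomenon is universal. For every finite set of spin values, every nondegenerate convex interaction, and all positive proportions of the spin values, the support of the Parisi measure at low temperature contains an interval $[q_0,\qea]$ with $q_0$ independent of the temperature. The exponents do not depend on the model: $1-\qea$ has order $\beta^{-2}$, and the distribution function has order $\beta^{-1}(1-q)^{-1/2}$. No symmetry is assumed. In particular, the result applies to the unconstrained Potts spin glass, whether or not color symmetry is broken.

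The proof shows that near overlap one, the Parisi equation splits into Ising equations, one for each wall along which two spin values are tied. A pseudogap in the distribution of the local field makes the junctions of these walls negligible.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Let $\Sigma=\{v_1,\dots,v_\kappa\}$ be a set of $\kappa\ge2$ points in the closed unit ball of $\R^D$ that spans $\R^D$. We view $\sigma\in\Sigma^N$ as a $D\times N$ matrix. The Hamiltonian is the centered Gaussian process with covariance
\[
\E[H_N(\sigma)H_N(\sigma')]=N\xi\big(\sigma\sigma'^{\sT}/N\big).
\]
The Potts spin glass \cite{ES} is the case in which $\Sigma$ is the standard basis of $\R^\kappa$ and $\xi(R)=|R|^2$. Here and below, inner products and norms of matrices and tensors are entrywise.

A probability vector $d=(d_1,\dots,d_\kappa)$ prescribes the proportion of each spin value. It determines a self-overlap $Q$ and a set $\Gamma(d)$ of possible overlaps:
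\[
Q=Q_d\coloneqq\sum_kd_kv_kv_k^\sT,\qquad
\Gamma(d)\coloneqq\Big\{\sum_{k,l}a_{kl}v_kv_l^\sT:\ a\succeq0,\ a_{kl}\ge0,\ \sum_la_{kl}=d_k\Big\}.
\]
If $P\in\Gamma(d)$, then $0\preceq P\preceq Q$, and the range of $Q-P$ lies in $\EE\coloneqq\operatorname{span}\{v_k-v_l\}$. Our assumptions are as follows.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $\xi(R)=\sum_{p\ge1}\ip{\mathsf C_p}{R^{\otimes p}}$ for positive-semidefinite $D^p\times D^p$ matrices $\mathsf C_p$, and $\sup_d\xi((1+\eps)Q_d)<\infty$ for some $\eps>0$.
\item\label{A2} $\xi$ is convex on each $\Gamma(d)$.
\item\label{A3} For every nonzero $u\in\R^D$, there is $p\ge2$ with $\ip{\mathsf C_p}{(uu^\sT)^{\otimes p}}>0$.
\end{enumerate}
Assumption~\ref{A1} describes a general mixture of $p$-spin interactions, and~\ref{A3} says that every component of the spin takes part in some interaction. Examples include mixed $p$-spin models with finitely many scalar spin values, clock and Ashkin--Teller spin glasses, convex multi-species models (encoded by a product set $\Sigma$), and the nondegenerate members of the generalized Potts family of Bates and Sohn \cite{BS}.

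\subsection{Parisi functional}
Fix an inverse temperature $\beta\ge1$. The order parameter is a left-continuous path $\pi\colon(0,1]\to\Gamma(d)$ that is nondecreasing with respect to $\preceq$. Let $\mu$ be the law of $\tr\pi(U)/\tr Q$ for $U$ uniform on $(0,1]$. Since the trace is injective on any ordered set of matrices, $\pi$ is the quantile function of $\mu$ composed with a Lipschitz synchronization map $P\colon\supp\mu\to\Gamma(d)$. We set $P(0)=0$ and $P(1)=Q$, and extend $P$ to $[0,1]$ by linear interpolation, so that $\tr P(t)=t\tr Q$. Define
\[
A(t)\coloneqq\nabla\xi(P(t)),\qquad\gamma(t)\coloneqq\beta\mu([0,t]).
\]
Gradients of $\xi$ are taken in the space of symmetric matrices, and a dot denotes a time derivative.

Given Lagrange multipliers $\lambda\in\R^\kappa$, put $\ell_k(x)\coloneqq\ip{v_k}{x}+\lambda_k$, and let $\Phi$ solve
\begin{equation}\label{pde}
\partial_t\Phi+\tfrac12\ip{\dot A}{\nabla^2\Phi+\gamma\nabla\Phi\nabla\Phi^\sT}=0,\qquad
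\Phi(1,x)=\frac1\beta\log\sum_ke^{\beta\ell_k(x)}.
\end{equation}
The solution is given by the Cole--Hopf transformation when $\gamma$ is a step function, and by continuity in general. Let $W$ be the centered Gaussian process with independent increments and $\E[W_tW_t^\sT]=A(t)$. The Parisi functional is
\[
\PP(\pi,\lambda)\coloneqq\beta\Big(\E\Phi(0,W_0)-\ip\lambda d-\frac12\int_0^1\gamma\ip P{\dot A}\dd t\Big).
\]
Let $F(d)$ be the limit, as $N\to\infty$ and then $\eps\to0$, of $N^{-1}\E\log\sum_\sigma e^{\beta H_N(\sigma)}$, where the sum is over configurations whose proportions are within $\eps$ of $d$. The Parisi formula reads
\begin{equation}\label{parisi}
F(d)=\inf_{\pi,\lambda}\PP(\pi,\lambda),
\end{equation}
and the unconstrained free energy converges to $\sup_dF(d)$. Formula \eqref{parisi} is due to Panchenko \cite{PanA,PanB} for the Potts spin glass and to Bates and Sohn \cite{BS} for the generalized Potts family. For general $\Sigma$ and convex $\xi$, it is the Legendre transform in $\lambda$ of the formula with self-overlap correction \cite{ChenSelf,CM}. Our theorems concern the minimizers of $\PP$. We use \eqref{parisi} only in Corollary~\ref{cor:potts}, and only for the Potts spin glass.

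The local field is the diffusion
\[
\mathrm dX_t=\gamma(t)\dot A(t)\nabla\Phi(t,X_t)\dd t+\mathrm dW_t,\qquad X_0=W_0,
\]
and we write $R(t)\coloneqq\E[\nabla\Phi\nabla\Phi^\sT(t,X_t)]$.

\begin{definition}
A \emph{Parisi pair} is a minimizer $(\pi,\lambda)$ of $\PP$ for which $R=P$ on $\supp\mu$. The corresponding $\mu$ is a \emph{Parisi measure}, and $\qea\coloneqq\max\supp\mu$.
\end{definition}

Parisi pairs exist whenever all $d_k$ are positive, and if $\xi$ is strongly convex, then every minimizer is a Parisi pair (Lemma~\ref{lem:exist}). In general, the condition $R=P$ fixes those entries of $\pi$ on which $\PP$ does not depend.

\subsection{The low-temperature phase}
Following \cite{AC}, we say that there is \emph{full replica symmetry breaking} if $\supp\mu$ contains an interval. Many models are expected to enter their glassy phase with a single step of replica symmetry breaking. Gardner \cite{Gardner} and Gross, Kanter and Sompolinsky \cite{GKS} predicted, for the Ising $p$-spin model and the Potts spin glass respectively, that further cooling produces a continuous hierarchy. Our main result is that this \emph{Gardner phase} is present in every model above.

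\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A3}, and let $\delta>0$. There are constants $\beta_0$, $C$ and $q_0<1$, depending only on $(\Sigma,\xi,\delta)$, with the following property. If $\beta\ge\beta_0$ and $\min_kd_k\ge\delta$, then every Parisi measure $\mu$ satisfies
\begin{enumerate}[label=\textup{(\alph*)}]
\item $q_0<\qea$ and $[q_0,\qea]\subseteq\supp\mu$;
\item $C^{-1}\le\beta^2(1-\qea)\le C$;
\item $C^{-1}\le\beta\sqrt{1-q}\,\mu([0,q])\le C$ for all $q\in[q_0,\qea]$.
\end{enumerate}
\end{theorem}

Finiteness of $\Sigma$ is used throughout the proof. For comparison, the spherical pure $p$-spin model has at most one step of replica symmetry breaking at every temperature \cite{Tal}.

The class in Theorem~\ref{thm:main} contains products of independent systems. Either hypothesis of the next result rules these out.

\begin{theorem}\label{thm:smooth}
In the setting of Theorem~\ref{thm:main}, suppose that $\Sigma$ is affinely independent, or that $\nabla^2\xi(Q)[uu^\sT,ww^\sT]>0$ for all nonzero $u,w\in\R^D$. Then on $(q_0,\qea)$, the measure $\mu$ has a $C^\infty$ density and the synchronization map $P$ is $C^\infty$.
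\end{theorem}

For the balanced Potts spin glass, Bates and Sohn \cite{BS} reduced the order parameter to a scalar one. No such reduction is available for the unconstrained model, because the optimal $d$ need not be balanced \cite{Mou}. Since our theorems require no symmetry, they apply nonetheless.

\begin{corollary}\label{cor:potts}
Consider the unconstrained Potts spin glass with $\kappa\ge2$ colors. There are $\beta_0$, $C$ and $q_0<1$, depending only on $\kappa$, such that the conclusions of Theorems~\ref{thm:main} and~\ref{thm:smooth} hold for every $\beta\ge\beta_0$, every maximizer $d$ of $F$, and every minimizer in \eqref{parisi}.
\end{corollary}

\begin{remark}
We make no claim about $\supp\mu$ below $q_0$ or about intermediate temperatures. In particular, we do not prove the one-step phase predicted in \cite{GKS}. Nonconvex models, whose free energy was recently identified in \cite{BCHIM}, are not covered.
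\end{remark}

\subsection{Related literature}
For Ising spins, Auffinger and Chen \cite{AC} showed that Parisi measures are smooth on intervals in their support, and our proof of Theorem~\ref{thm:smooth} extends their bootstrap. Auffinger, Chen and Zeng \cite{ACZ} proved that the number of levels diverges as $\beta\to\infty$. At a fixed temperature, any finite number of levels can occur \cite{AL}.

For the Sherrington--Kirkpatrick (SK) model, full replica symmetry breaking was proved by Zhou \cite{ZhouSK} near the critical temperature and by Lopatto \cite{LopA,LopB} throughout the glassy phase. Its zero-temperature limit is treated in \cite{ChenFRSB,OAI}. Zhou \cite{ZhouG} established both of Gardner's transitions for the Ising pure $p$-spin model. These are the results closest to ours. They describe the whole support, but for particular models with a scalar Parisi equation. The exponents in Theorem~\ref{thm:main}, and the pseudogap of Section~\ref{sec:pseudo}, originate in the physics literature on the SK model \cite{PT,SD,Pankov}.

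We take from these works the strategy of excluding a gap through the third derivative of the self-consistency function. The shape inequalities in Lemma~\ref{lem:shape}, apart from the last, are due to Lopatto \cite{LopA}; we include proofs. For the zero-field SK model, positivity of that third derivative on gaps appears in \cite{Pei}. We need a quantitative version that tolerates a change of initial law, and we obtain it from a sum-of-squares identity in the spirit of Cheng and Geng \cite{CG}. The optimality conditions are matrix versions of those in \cite{AC,JT}, and \eqref{pde} is studied in \cite{ChenPDE}. The main new ingredients are the a priori bound in Proposition~\ref{prop:apriori}, the pseudogap estimate, and the reduction of the matrix-valued problem to scalar ones.

\subsection{Organization of the paper}
Section~\ref{sec:overview} states four propositions and deduces the two theorems. Section~\ref{sec:prelim} derives the optimality conditions, and Section~\ref{sec:apriori} proves the a priori estimates. The pseudogap is established in Section~\ref{sec:pseudo} and the scalar inequality in Section~\ref{sec:scalar}. Section~\ref{sec:walls} combines them. Corollary~\ref{cor:potts} is proved in Appendix~\ref{sec:app}.

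\section{Proof overview}\label{sec:overview}
Fix a Parisi pair with $\min_kd_k\ge\delta$. Positive constants $c$ and $C$ may change from line to line, and they depend only on $(\Sigma,\xi,\delta)$. Inside expectations, functions of $(t,x)$ are evaluated at $(t,X_t)$.

By \ref{A1}, each $\nabla^j\xi(P)[S_1,\dots,S_j]$ is nonnegative and nondecreasing in its positive-semidefinite arguments $P,S_1,\dots,S_j$. Hence $0\preceq\dot A\preceq CI$. By \ref{A3} and compactness,
\begin{equation}\label{nondeg}
\nabla\xi(P)\succeq cI,\qquad\nabla^2\xi(P)[S,S]\ge c|S|^2\qquad\text{if $Q/2\preceq P\preceq Q$ and $S\succeq0$}.
\end{equation}
Since $Q\succeq cI$, there is a constant $t_1<1$ with $P(t_1)\succeq Q/2$.

\subsection{Optimality conditions and a priori bounds}
Put $\alpha_k\coloneqq\partial\Phi/\partial\lambda_k$. Then $\alpha$ is a probability vector and $\nabla\Phi=\sum_k\alpha_kv_k$. Define
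\[
H\coloneqq\nabla^2\Phi,\qquad V\coloneqq\sum_{k<l}\alpha_k\alpha_l(v_k-v_l)(v_k-v_l)^\sT,\qquad
f(t)\coloneqq\int_t^1\ip{\dot A}{R-P}\dd u.
\]

\begin{proposition}\label{prop:opt}
We have $\E\alpha=d$, $\E V=Q-R$, $\dot R=\E[H\dot AH]$, and $\gamma V\preceq H\preceq\beta V$. Moreover, for every $q\in\supp\mu$,
\begin{equation}\label{sumrule}
\E H(q,X_q)=\int_q^1\gamma\dot P\dd u,\qquad f(q)=\min\{f(t):\min\supp\mu\le t\le1\}.
\end{equation}
\end{proposition}

In particular, $f(q)\le f(1)=0$. Taylor's formula and \eqref{nondeg} then give, for $q\in\supp\mu$,
\begin{equation}\label{variance}
\int_q^1\E\ip{\dot A}V\dd u\ge\int_q^1\ip{\dot A}{Q-P}\dd u
=\xi(Q)-\xi(P(q))-\ip{A(q)}{Q-P(q)}\ge c(1-q)^2.
\end{equation}
The natural small parameter at time $t$ is $\tau(t)\coloneqq1-t+\beta^{-2}$.

\begin{proposition}\label{prop:apriori}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $t\in[0,1]$, $\int_0^1\gamma(u\wedge t)^2\dd u\le C\log(3/\tau(t))$.
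\item For every $t<1$, there is $t'<1$ such that $\supp\mu$ meets $[t,t']$ for all large $\beta$. Both $t'$ and the threshold for $\beta$ depend only on $(\Sigma,\xi,\delta,t)$.
\end{enumerate}
\end{proposition}

Part (a) and $\gamma\le\beta$ imply
\begin{equation}\label{gammabound}
\gamma(t)^2\le\frac{C\log(3/\tau(t))}{\tau(t)},\qquad\int_t^1\gamma\dd u\le C\Big((1-t)\log\frac3{1-t}\Big)^{1/2}.
\end{equation}

\subsection{Convexity near overlap one}
Fix a time $t$, and put $m=\gamma(t)$, $\Delta=\dot A(t)$ and $\sD=\Delta^{1/2}\nabla$. For symmetric matrices $S$ and $S_i$, define $\KK S\coloneqq\E[HSH]$ and
\[
\TT(S_1,S_2,S_3)\coloneqq\E\big[\ip{\nabla^3\Phi}{(S_1\otimes S_2\otimes S_3)\nabla^3\Phi}-2m\tr(HS_1HS_2HS_3)\big].
\]
With subscripts denoting $\sD$-derivatives, set
\begin{gather*}
n\coloneqq\tr\KK\Delta=\tr\dot R,\qquad g\coloneqq\ip\Delta{\KK\Delta}=\E|\sD^2\Phi|^2,\\
\mathcal I\coloneqq|\sD^4\Phi|^2-12m\sum_{i,j,k,l}\Phi_{ij}\Phi_{ikl}\Phi_{jkl}+6m^2\tr\big((\sD^2\Phi)^4\big).
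\end{gather*}
Note that $g\le Cn$.

\begin{lemma}\label{lem:ito}
Almost everywhere, $\ip{S_1}{\dot\KK S_2}=\TT(S_1,S_2,\Delta)$. On an open interval disjoint from $\supp\mu$,
\begin{align}
-f''&=g-\ip\Delta{\dot P}+\ip{\dot\Delta}{R-P},\label{f2}\\
-f''''&=\E\mathcal I+6\TT(\dot\Delta,\Delta,\Delta)+3\ip{\dot\Delta}{\KK\dot\Delta}+4\ip{\ddot\Delta}{\KK\Delta}+O(1).\label{f4}
\end{align}
\end{lemma}

\begin{proof}
By differentiating \eqref{pde}, we see that along $X$ the drift of $H$ is $-mH\Delta H$, and the drift of $\Phi_{ijk}$ is $-m\sum_l(\Phi_{il}\Phi_{ljk}+\Phi_{jl}\Phi_{ilk}+\Phi_{kl}\Phi_{ijl})$. It\^o's formula gives the first claim. It also gives $\dot\TT(\Delta,\Delta,\Delta)=\E\mathcal I$ wherever $\gamma$ is constant. Off the support, $P$ is affine, so all derivatives of $\Delta$ are bounded. Now differentiate $-f'=\ip\Delta{R-P}$ three times.
\end{proof}

We need two lower bounds on $\E\mathcal I$. The first is crude but holds at all times.

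\begin{proposition}\label{prop:crude}
If $t\ge t_1$, $M\ge m\vee1$ and $0\preceq S\preceq CI$, then
\[
\E\mathcal I\ge M^4g-CM^6,\qquad\TT(S,\Delta,\Delta)\ge-CM^2(1+n).
\]
\end{proposition}

The second is the central estimate of the paper. Given $a\in\supp\mu$, we write
\begin{equation}\label{scales}
\tau\coloneqq\tau(a),\qquad L\coloneqq\log(3/\tau),\qquad M\coloneqq\gamma(a)+\tau^{-1/2},
\end{equation}
so that $1\le M^2\tau\le CL$. The symbol $o(1)$ denotes a quantity that tends to zero with $\tau$, at a rate depending only on $(\Sigma,\xi,\delta)$. Call $t\ge a$ \emph{admissible for $a$} if $\gamma(t)=\gamma(a)$ and $Q-P(t)\succeq\tau(Q-P(a))$.

\begin{proposition}\label{prop:key}
If $\tau$ is small enough and $t$ is admissible for $a$, then for every $\theta\in(0,1)$,
\begin{align}
\E\mathcal I&\ge M^4\big(c\theta^2g-C\theta^3n-o(1)\big),\label{key1}\\
M^2\,\E\ip\Delta V&\le Cn+o(1),\label{key2}\\
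\E\tr H&\ge cM\big(\E\tr V-o(1)\tau\big).\label{key3}
\end{align}
\end{proposition}

Here is the idea. For $t$ near $1$, the function $\Phi$ is close to $\ell\coloneqq\max_k\ell_k$, and its Hessian is concentrated near the \emph{walls} $\{\ell_k=\ell_l=\ell\}$. Near a single wall, \eqref{pde} is an Ising equation in the normal coordinate, and its contribution to $\E\mathcal I$ is positive. We have no sign information at the \emph{junctions}, where three of the $\ell_k$ are nearly maximal. A volume bound would give these regions probability about $\tau$, which is exactly the critical order. We gain a power of $\tau$ by showing that the density of $X_t$ is small near the walls.

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. Exclude gaps near one.}
Suppose $a<b$ belong to $\supp\mu$ and $\mu((a,b))=0$. We use the notation \eqref{scales} and show that $\tau$ cannot be small. Put $h=b-a$ and $\psi(t)=(t-a)(b-t)$. By \eqref{sumrule} and the condition $R=P$, the function $f-f(a)$ is nonnegative on $[a,b]$ and vanishes to second order at both endpoints. Integration by parts gives
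\begin{equation}\label{gapid}
\int_a^b\psi f''=-2\int_a^b(f-f(a))\le0,\qquad\int_a^b\psi^2f''''=24\int_a^b(f-f(a))\ge0.
\end{equation}
Also $\int_a^bn=\tr(P(b)-P(a))\le h$, and so $\int_a^bg\le Ch$. On $[a,b]$ we have $|R-P|\le C\tau$, and $\ip\Delta{\dot P}\ge c$ by \eqref{nondeg}. For small $\tau$, it follows from \eqref{f2} and \eqref{gapid} that $\int\psi g\ge ch^3$. By Cauchy--Schwarz, $\int\psi^2g\ge ch^5$.

In \eqref{f4}, the matrix $\dot\Delta=\nabla^3\xi(P)[\dot P,\dot P]$ is positive-semidefinite. Hence the third term is nonnegative, and Proposition~\ref{prop:crude} applies to the second. The fourth term is $O(n)$. Every $t\le b-\tau h$ in $(a,b)$ is admissible for $a$, so Propositions~\ref{prop:crude} and~\ref{prop:key} yield
\[
-f''''\ge M^4\big(c\theta^2g-C\theta^3n-o(1)(1+n)\big)-CM^6\mathbf 1\{t>b-\tau h\}.
\]
Multiply by $\psi^2$, integrate, and use \eqref{gapid}:
\[
0\ge M^4h^5\big(c\theta^2-C\theta^3-o(1)-CM^2\tau^3\big).
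\]
Fix $\theta$ so that $c\theta^2>C\theta^3$. Since $M^2\tau\le CL$, the inequality fails for small $\tau$.

Thus there is a constant $t_2<1$ such that $\supp\mu\cap[t_2,1]$ is connected for large $\beta$. By Proposition~\ref{prop:apriori}(b), this set contains a point below some constant $q_0<1$. Finally, $\qea\to1$ as $\beta\to\infty$, by \eqref{gammabound} and $\gamma(\qea)=\beta$. This proves (a). We are free to increase $q_0$ below.

\emph{Step 2. Upper bounds.}
Let $q\in[q_0,\qea]$. Each time in $[q,\qea]$ is admissible for itself, and each time in $[\qea,1-\tau(\qea)(1-\qea)]$ is admissible for $\qea$. The remaining times contribute at most $C\tau(q)(1-q)^2$ to the left side of \eqref{variance}. Since $\int_q^1n\le1-q$, we deduce from \eqref{variance} and \eqref{key2} that
\[
c\gamma(q)^2(1-q)^2\le C\int_q^1(1+n)\le C(1-q).
\]
This is the upper bound in (c), and the case $q=\qea$ is the upper bound in (b). By monotonicity of $(1-q)^{-1/2}$, the bound $\gamma(q)\le C(1-q)^{-1/2}$ extends to $q>\qea$.

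\emph{Step 3. Lower bounds.}
For almost every $t\in[q_0,\qea]$, Proposition~\ref{prop:opt} gives
\[
\tr Q=n\le C\E|H|^2\le C\beta^2\E\tr V\le C\beta^2(1-t).
\]
This completes (b) and shows that $\tau(q)\le C(1-q)$ on $[q_0,\qea]$. By \eqref{sumrule} and \eqref{key3}, we get $\int_q^1\gamma\ge c\sqrt{1-q}$. By Step 2, there is a constant $\eta\in(0,1)$ such that $[1-\eta(1-q),1]$ contributes at most half of this lower bound. Hence $\gamma(1-\eta(1-q))\ge c(1-q)^{-1/2}$. Replacing $q_0$ by $1-\eta(1-q_0)$ completes (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Write $\XX=\nabla^2\xi(P(t))$. Since $R=P$ on $[q_0,\qea]$, we have $\dot P=\KK\XX\dot P$ almost everywhere there. We claim that $\KK\XX$ maps every nonzero positive-semidefinite matrix $S$ on $\EE$ to a positive-definite one.

Under the second hypothesis this is clear, because $\XX S\succ0$, and $H\succeq\gamma V$ is definite on $\EE$. Suppose instead that $\Sigma$ is affinely independent. By \eqref{nondeg}, some column $w$ of $(\XX S)^{1/2}$ is not orthogonal to $\EE$. Given a nonzero $u\in\EE$, there are $k,l$ such that $v_k-v_l$ is orthogonal to neither $u$ nor $w$. By affine independence, there is a segment parallel to $w$ such that $\ell_k$ exceeds all other $\ell_j$ by an arbitrarily large amount at one end, and $\ell_l$ does so at the other. Along this segment $\ip u{\nabla\Phi}$ is not constant. Since $X_t$ has a positive density, $\ip{(\KK\XX S)u}u\ge\E\ip{Hw}u^2>0$, as claimed.

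By the Perron--Frobenius theorem for cones, $\KK\XX$ has a unique positive-semidefinite eigenvector of given trace, and its eigenvalue is algebraically simple. So $\dot P$ is a smooth function of $\KK\XX$, and in particular it is Lipschitz in $t$. Differentiate $\dot P=\KK\XX\dot P$ and pair the result with $\Delta=\XX\dot P$. Both $\KK$ and $\XX$ are self-adjoint, so the terms containing $\ddot P$ cancel. We are left with $\TT(\Delta,\Delta,\Delta)+\nabla^3\xi(P)[\dot P,\dot P,\dot P]=0$, that is,
\[
\gamma=\frac{\E|\sD^3\Phi|^2+\nabla^3\xi(P)[\dot P,\dot P,\dot P]}{2\,\E\tr((\sD^2\Phi)^3)}.
\]
This holds almost everywhere, and hence everywhere on $(q_0,\qea)$ by right-continuity. Thus $\gamma$ is continuous there. If $\gamma$ and $\dot P$ are $C^r$, then It\^o's formula shows that the expectation of any polynomial in the derivatives of $\Phi$ is $C^{r+1}$. The same is then true of $\dot P$ and of $\gamma$. Induction completes the proof.
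\end{proof}

\section{Parisi functional preliminaries}\label{sec:prelim}
We regard $\mathrm d\gamma=\beta\,\mathrm d\mu$ as a measure, with $\gamma(0-)=0$. By It\^o's formula and Girsanov's theorem, the law of $X$ on $[t,t']$ started from $x$ has density
\begin{equation}\label{girsanov}
\exp\Big(\gamma(t')\Phi(t',Z_{t'})-\gamma(t)\Phi(t,x)-\int_{(t,t']}\Phi(u,Z_u)\dd\gamma(u)\Big)
\end{equation}
with respect to the law of $Z_u=x+W_u-W_t$. Differentiating \eqref{pde} shows that $\alpha(t,X_t)$ is a martingale. Since $\alpha_ke^{\beta\Phi}=e^{\beta\ell_k}$ at time $1$, we obtain
\begin{equation}\label{alphaformula}
\alpha_k(t,x)=\E\exp\Big(\beta\ell_k(Z_1)-\gamma(t)\Phi(t,x)-\int_{(t,1]}\Phi(u,Z_u)\dd\gamma(u)\Big).
\end{equation}
This expresses the derivatives of $\log\alpha_k$ of order $j\ge1$ in $(x,\lambda)$ through those of $\Phi$ of order at most $j$. By induction, all of these derivatives are bounded, uniformly in $\gamma$ for fixed $\beta$. Consequently, the derivatives of $\Phi$ converge uniformly when $\gamma$ is approximated in $L^1$ by step functions. This justifies our computations for general $\gamma$.

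\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Optimality in $\lambda$ gives $\E\alpha=d$, and hence $\E V=Q-R$. The formula for $\dot R$ follows from $\mathrm d\nabla\Phi(t,X_t)=H\dd W_t$. For $l\ne k$, differentiating \eqref{alphaformula} gives
\[
h_{kl}\coloneqq-\partial_{\lambda_l}\alpha_k=\gamma(t)\alpha_k\alpha_l+\int_{(t,1]}\E[\alpha_k\alpha_l(u,X_u)\mid X_t=x]\dd\gamma(u).
\]
The function $\Phi$ depends on $(x,\lambda)$ only through the numbers $\ell_k(x)$, and $\sum_k\alpha_k=1$. Therefore
\begin{equation}\label{hessian}
\nabla\alpha_k=\sum_{l\neq k}h_{kl}(v_k-v_l),\qquad
H=\gamma(t)V+\int_{(t,1]}\E[V(u,X_u)\mid X_t=x]\dd\gamma(u).
\end{equation}
Since $V(u,X_u)$ is a supermartingale, $\gamma V\preceq H\preceq\beta V$. Taking expectations gives
\begin{equation}\label{EH}
\E H+\gamma(t)R(t)=\beta Q-\int_{(t,1]}R\dd\gamma.
\end{equation}
For $t\in\supp\mu$ we may replace $R$ by $P$ here, and integration by parts yields the first identity in \eqref{sumrule}.

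The difference of two solutions of \eqref{pde} solves a linear equation. Its Feynman--Kac representation shows that the derivative of $\E\Phi(0,W_0)$ in a feasible direction $(A',\gamma')$ with $A'(0)=0$ is
\begin{equation}\label{variation}
\frac12\int\big(\ip{\dot A'}{\E H+\gamma R}+\gamma'\ip{\dot A}R\big)\dd t.
\end{equation}
Keep $P$ fixed and move $\mu$ toward any probability measure $\tilde\mu$ on $[\min\supp\mu,1]$. The derivative of $\PP$ is $\frac{\beta^2}2\int f\dd(\tilde\mu-\mu)$. It must be nonnegative, which proves the second identity.
\end{proof}

\begin{lemma}\label{lem:exist}
If all $d_k$ are positive, then a Parisi pair exists. If $\xi$ is strongly convex, then every minimizer of $\PP$ is a Parisi pair.
\end{lemma}

\begin{proof}
Adding a constant to all $\lambda_k$ does not change $\PP$, so we always normalize $\ip\lambda d=0$. Since $\E\Phi(0,W_0)\ge\max_k\lambda_k$, a minimizer exists by Helly's selection theorem. The derivation of \eqref{EH} did not use $R=P$, and $\E\alpha=d$ implies $R(t)\in\Gamma(d)$.

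Extend $P$ by constants to $[-1,2]$, and extend $R$ by linear interpolation with $R(-1)=0$ and $R(2)=Q$. This change of parametrization does not affect $\PP$. By \eqref{EH} and \eqref{variation}, the derivative of $\PP$ in the direction $R-P$, with $\mu$ fixed, is
\[
-\frac{\beta^2}2\int\nabla^2\xi(P)[R-P,R-P]\dd\mu.
\]
For strongly convex $\xi$, this forces $R=P$ on $\supp\mu$. In general, take Parisi pairs for $\xi+\eps|\cdot|^2$ and let $\eps\to0$ along a subsequence for which $(\mu,P,\lambda)$ converges. The limit is a minimizer. By \eqref{girsanov}, the functions $R$ converge uniformly, so the identity $R=P$ on the support passes to the limit.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{Growth of the order parameter}
A large value of $\gamma$ drives the martingale $\alpha$ to the vertices of the simplex exponentially fast, whereas \eqref{variance} limits how early it can arrive.

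\begin{proof}[Proof of Proposition~\ref{prop:apriori}(a)]
For a nonempty proper subset $S$ of $\{1,\dots,\kappa\}$, let $\alpha_S=\sum_{k\in S}\alpha_k$, $b_S=\alpha_S(1-\alpha_S)$ and $N_S=\E\sqrt{b_S}$. It\^o's formula gives
\[
\dot N_S=-\tfrac18\E\big[b_S^{-3/2}|\dot A^{1/2}\nabla\alpha_S|^2\big]\le0.
\]
Fix $t<1$. For a small constant $c_1$, let $\mathcal G$ be the set of times at which some $S$ satisfies both $N_S\ge c_1(1-t)$ and $\dot N_S\le-c_1\gamma^2N_S$. Integrating $\dot N_S/N_S$ and summing over $S$, we get $\int_{\mathcal G}\gamma^2\le C\log(3/(1-t))$.

We claim that $|\mathcal G\cap[q,1]|\ge c(1-q)$ for every $q\in\supp\mu\cap[0,t]$. On $[q,1]$ we have $\E\tr V\le1-q$, and hence $\E b_S\le C(1-q)$. By \eqref{variance}, there is a subset of $[q,1]$ of measure at least $c(1-q)$ on which $\E\ip{\dot A}V\ge c(1-q)$. At each such time, some column $w$ of $\dot A^{1/2}$ satisfies $\E\ip{Vw}w\ge c(1-q)$.

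Write $\ip w{v_k}$ as a constant plus $\sum_S\delta_S\mathbf 1\{k\in S\}$, where $S$ ranges over the superlevel sets and the $\delta_S$ are the gaps between consecutive values. Since $\ip{Vw}w$ is the variance of this function under $\alpha$, it is at most $\kappa\sum_S\delta_S^2b_S$. So some $S$ has $\delta_S^2\E b_S\ge c(1-q)$. This forces both $\delta_S\ge c$ and $N_S\ge\E b_S\ge c(1-q)$. By \eqref{hessian},
\[
|\dot A^{1/2}\nabla\alpha_S|\ge\ip w{\nabla\alpha_S}=\sum_{k\in S,\,l\notin S}h_{kl}\ip w{v_k-v_l}\ge\delta_S\gamma b_S,
\]
and the claim follows. By Fubini's theorem,
\[
\int_0^1\gamma(u\wedge t)^2\dd u=\int_{[0,t]}(1-q)\dd(\gamma^2)(q)\le C\int_{\mathcal G}\gamma^2\le C\log\frac3{1-t}.
\]
If $1-t<\beta^{-2}$, apply this bound at time $1-\beta^{-2}$ and use $\gamma\le\beta$.
\end{proof}

Duhamel's formula and $|\nabla\Phi|\le1$ give
\begin{equation}\label{timereg}
0\le\Phi(u,x)-\Phi(t,x)\le C\Big(\sqrt{t-u}+\int_u^t\gamma\Big),\qquad u\le t.
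\end{equation}
In particular, by \eqref{gammabound},
\begin{equation}\label{nearmax}
0\le\Phi(t,x)-\ell(x)\le C\sqrt{\tau(t)\log(3/\tau(t))}.
\end{equation}
The same bounds hold if $\lambda$ is replaced by $0$. Comparing the optimal $\lambda$ with $0$, we find
\begin{equation}\label{lambdabound}
\max_k\lambda_k\le\E\Phi(0,W_0)\le C.
\end{equation}
Since $\ip\lambda d=0$, it follows that $|\lambda|\le C$.

\subsection{The density of the local field}

\begin{lemma}\label{lem:density}
For $t\ge t_1$, the density $\rho_t$ of $X_t$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\nabla\log\rho_t(x)|\le C(\gamma(t-)+1+|x|)$. If $u\le t$ and $\log\chi$ is $K$-Lipschitz, then the density of $X_t$ under $\chi(X_u)\dd\P$ obeys the same bound with $\gamma(t-)+K$ in place of $\gamma(t-)$.
\item $\log\rho_t-\gamma(t-)\Phi(t,\cdot)$ is concave.
\item If $t_1\le u\le t$ and $r\ge C\int_u^1\gamma$, then $\rho_t(x)\le\sup_{|y-x|\le r}\rho_u(y)+Ce^{-cr^2/(1-u)}$.
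\item $c\,\tau(t)^Ce^{-C|x|^2}\le\rho_t(x)\le Ce^{-c|x|^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the density of $W_t$, which is uniformly nondegenerate by \eqref{nondeg}. Given $W_t=x$, we have $W_u=A(u)A(t)^{-1}x+Z_u$, where $Z$ is a centered Gaussian process whose law does not depend on $x$. Moreover, $\E|Z_u|^2\le C(t-u)$ and $|A(u)A(t)^{-1}-I|\le C(t-u)$. By \eqref{girsanov},
\[
\rho_t(x)=\varphi_t(x)\,\E\exp\int_{[0,t)}\big(\Phi(t,x)-\Phi(u,A(u)A(t)^{-1}x+Z_u)\big)\dd\gamma(u).
\]
Part (a) follows by differentiation, with or without the factor $\chi$. Part (b) follows from Pr\'ekopa's theorem, because $\Phi$ is convex in $x$.

By Jensen's inequality and \eqref{timereg},
\[
\log\frac{\rho_t(x)}{\varphi_t(x)}\ge-C\int_0^t\Big(\gamma|x|+\gamma^2+\frac\gamma{\sqrt{t-u}}\Big)\dd u\ge-C|x|-C\log\frac3{\tau(t)}.
\]
For the last term of the integrand, we used \eqref{gammabound} on $\{t-u\le\tau(t)\}$, and Cauchy--Schwarz with Proposition~\ref{prop:apriori}(a) on the complement. This is the lower bound in (d). The upper bound at $t=t_1$ is clear, since $\gamma(t_1)\le C$.

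Given $W$, the map $\phi$ sending $X_u$ to $X_t$ is a diffeomorphism with Jacobian $\exp\int_u^t\gamma\ip{\dot A}H\ge1$. Hence $\rho_t(x)\le\E\rho_u(\phi^{-1}(x))$. Since $|\phi^{-1}(x)-x|\le|W_t-W_u|+C\int_u^t\gamma$, we obtain the upper bound in (d) and then (c).
\end{proof}

Let $z\in\EE$ be a unit vector. By convexity, \eqref{nearmax} and $|\lambda|\le C$, the function $\ip z{\nabla\Phi}$ increases by at least $c$ along each segment $[x-Cz,x+Cz]$ with $|x|\le1$. Therefore
\begin{equation}\label{Hlower}
\E\ip{Hz}z\ge c\inf_{|x|\le C}\rho_t(x).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}(b)]
We may assume $t\ge t_1$. By \eqref{gammabound}, $\gamma(t)$ is bounded in terms of $t$. So for large $\beta$, there is a smallest support point $b\ge t$, and $\gamma(b-)\le\gamma(t)$. By Lemma~\ref{lem:density}(a) and (d), the right side of \eqref{Hlower} at time $b$ is at least $ce^{-C\gamma(t)}$. The left side is at most $\int_b^1\gamma$, by \eqref{sumrule}. Now \eqref{gammabound} bounds $1-b$ from below.
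\end{proof}

\subsection{Derivative bounds}
For a pair $e=\{k,l\}$, let $\Phi^e$ solve \eqref{pde} with the same $A$ and $\gamma$, but with only the terms $k$ and $l$ in the terminal condition. The matrix $\dot A$ may be degenerate, so the next lemma uses only ellipticity in an integrated sense.

\begin{lemma}\label{lem:derivatives}
If $\tau$ is small and $t$ is admissible for $a$, then $|\nabla^j\Phi(u,x)|+|\nabla^j\Phi^e(u,x)|\le\tau^{-C}$ for all $1\le j\le5$, $u\le t$ and $x\in\R^D$.
\end{lemma}

\begin{proof}
Let $z\in\EE$ be a unit vector. By \eqref{sumrule}, \eqref{Hlower} and Lemma~\ref{lem:density}(d), there is a constant $C_0$ such that $\int_a^1\gamma\ip{\dot Pz}z\ge\tau^{C_0}$. By \eqref{gammabound}, the times after $1-\tau^{3C_0}$ contribute at most half of this lower bound, and $\gamma\le\tau^{-2C_0}$ at earlier times. Hence $\ip{(Q-P(a))z}z\ge\tau^{3C_0}/2$. By admissibility, there is $t'=1-\tau^{C_1}>t$ such that $P(t')-P(t)\succeq\tau^{C_1}zz^\sT$ for all such $z$. Put $\Theta_u=A(t')-A(u)$. Monotonicity of $\nabla^2\xi$ and \eqref{nondeg} give
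\begin{equation}\label{elliptic}
\ip{\Theta_uz}z\ge c\tau^{C_1},\qquad u\le t.
\end{equation}

We claim that for all $u\le t'$, $w\in\R^D$ and $j\ge0$,
\begin{equation}\label{smoothing}
|\partial_{\Theta_uw}^j\nabla\Phi(u,x)|\le C_j(1+\gamma(t'))^j\ip{\Theta_uw}w^{j/2}.
\end{equation}
Use \eqref{girsanov} to write $\nabla\Phi(u,x+h\Theta_uw)$ as a weighted expectation of $\nabla\Phi(t',\cdot)$. By the Cameron--Martin formula, we may replace the path by $r\mapsto x+h\Theta_rw+W_r-W_u$ if we insert the factor
\[
\exp\big(h\ip w{W_{t'}-W_u}-\tfrac12h^2\ip{\Theta_uw}w\big).
\]
The endpoint of the new path does not depend on $h$. Differentiate $j$ times at $h=0$. The result is an expectation, under the law of $X$, of $\nabla\Phi(t',X_{t'})$ times products of $h$-derivatives of the exponent. These involve $\ip w{X_{t'}-X_u}$, whose $L^p$ norms are at most $C_p(1+\gamma(t'))\ip{\Theta_uw}w^{1/2}$. They also involve $\partial^i_{\Theta_rw}\Phi(r,\cdot)$ for $i\le j$, integrated against a measure of mass $\gamma(t')$. The latter are controlled by \eqref{smoothing} at order $i-1$, because $|\Theta_rw|^2\le C\ip{\Theta_rw}w\le C\ip{\Theta_uw}w$. So \eqref{smoothing} follows by induction.

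The function $\nabla\Phi$ is invariant under translations by $\EE^\perp$. By \eqref{elliptic}, each unit vector is congruent modulo $\EE^\perp$ to some $\Theta_uw$ with $|w|\le\tau^{-C}$. The lemma now follows from \eqref{smoothing}, \eqref{gammabound} and polarization. The proof for $\Phi^e$ is identical.
\end{proof}

\section{The pseudogap}\label{sec:pseudo}
Fix $a\in\supp\mu$ with $\tau$ small. We call $\ell(x)-\ell_k(x)$ the \emph{deficit} of $k$ at $x$. The sum rule \eqref{sumrule} says that the density is small on average over the walls. We use log-concavity to make this statement pointwise.

\begin{proposition}\label{prop:pseudo}
If $|x|\le L$ and at least two deficits at $x$ are at most $\tau^{1/4}$, then $\rho_a(x)\le\tau^c$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choose a scale and an earlier time.}
Let $\eta=1/(10D)$. By the pigeonhole principle, there is $r=\tau^{\eta^i/4}$ with $0\le i<\kappa$ such that no deficit at $x$ lies in $(r,r^\eta]$. Let $S$ be the set of indices with deficit at most $r$, so that $|S|\ge2$.

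Since $\log(1/r)\ge cL$, Proposition~\ref{prop:apriori}(a) provides a time $u$ with $r^2\le1-u\le r^{1.9}$ and $\gamma(u)^2\le C/(1-u)$. Let $q\le a$ be the smallest support point in $[u,1]$, and put $\bar r=\sqrt{1-u}\,L^{2/3}$. Then $\gamma(q-)\le\gamma(u)$. Using \eqref{gammabound} and \eqref{nearmax}, we have
\begin{equation}\label{goodtime}
r\le\bar r\le r^{0.9},\qquad\gamma(q-)\bar r=o(L),\qquad\int_q^1\gamma+\sup|\Phi(q,\cdot)-\ell|=o(\bar r).
\end{equation}
By Lemma~\ref{lem:density}(a), $\rho_q$ changes by a factor $\tau^{o(1)}$ over distances $O(\bar r)$ within the ball of radius $2L$. Lemma~\ref{lem:density}(c) thus gives
\begin{equation}\label{backintime}
\rho_a(x)\le\tau^{o(1)}\rho_q(x)+\tau.
\end{equation}

\emph{Step 2. Propagate the density along a wall.}
Choose an edge $[v_k,v_l]$ of the convex hull of $\{v_j:j\in S\}$. Its normal cone
\[
\mathcal N=\Big\{z\in\R^D:\ip z{v_k}=\ip z{v_l}=\max_{j\in S}\ip z{v_j}\Big\}
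\]
has dimension $D-1$. If $z\in\mathcal N$ and $|z|\le r^\eta/4$, then $k$ and $l$ have deficit at most $r$ everywhere on $[x,x+z]$. So $\Phi(q,\cdot)$ is within $C\bar r$ of an affine function on this segment. By Lemma~\ref{lem:density}(d), $-CL^2\le\log\rho_q\le C$ there. For $y=x+L^{-2}z$, Lemma~\ref{lem:density}(b) and \eqref{goodtime} give
\[
\log\rho_q(y)\ge(1-L^{-2})\log\rho_q(x)+L^{-2}\log\rho_q(x+z)-o(L)\ge\log\rho_q(x)-o(L).
\]

\emph{Step 3. Apply the sum rule.}
Let $w$ be the unit vector parallel to $v_k-v_l$. For $y$ as above and $h>0$,
\[
\Phi(q,y+hw)+\Phi(q,y-hw)-2\Phi(q,y)\ge h|v_k-v_l|-C\bar r.
\]
Taking $h$ to be a large multiple of $\bar r$, we see by convexity that the integral of $\ip{Hw}w$ over $[y-hw,y+hw]$ is at least $c$. The points $y$ fill a subset of $x+w^\perp$ whose $(D-1)$-dimensional measure is at least $c(r^\eta/L^2)^{D-1}$. Therefore, by \eqref{sumrule} and \eqref{goodtime},
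\[
\tau^{o(1)}r^{0.1}\rho_q(x)\le\E\tr H(q,X_q)\le\int_q^1\gamma\le r^{0.9}.
\]
Since $r\le\tau^c$, the result follows from \eqref{backintime}.
\end{proof}

\begin{corollary}\label{cor:junction}
Let $\eps=\sqrt\tau L^3$. The probability that three deficits at $X_a$ are at most $20\eps$ is at most $\tau^{1+c}$.
\end{corollary}

\begin{proof}
We may restrict to $|X_a|\le L$, by Lemma~\ref{lem:density}(d). If the three spin values are not collinear, then the region in question has volume at most $C\eps^2L^D$, and Proposition~\ref{prop:pseudo} applies.

Suppose instead that $v_j=\theta v_k+(1-\theta)v_l$ with $0<\theta<1$, and that the region is nonempty. The constant function $\ell_j-\theta\ell_k-(1-\theta)\ell_l$ is then at most $20\eps$. So the deficit of $j$ is at least $c|\ell_k-\ell_l|-20\eps$ everywhere. By Lemma~\ref{lem:density}(d), $d_j=\E\alpha_j(1,X_1)\le C(\eps+\beta^{-1})$. This contradicts $d_j\ge\delta$.
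\end{proof}

\section{The scalar inequality}\label{sec:scalar}
In this section, $x\in\R$ and primes denote $x$-derivatives. Let $\sigma\colon[t_0,1]\to[0,C]$ be measurable, assume $\gamma(t_0)>0$, and consider
\begin{equation}\label{scalarpde}
\partial_u\Psi+\tfrac\sigma2(\Psi''+\gamma\Psi'^2)=0,\qquad\Psi(1,x)=\beta^{-1}\log(2\cosh\beta x).
\end{equation}
Let $Y$ be a diffusion on $[t_0,1]$ with drift $\gamma\sigma\Psi'$ and infinitesimal variance $\sigma$. Write $B=\Psi'$ and $G=\Psi''$.

\begin{proposition}\label{prop:scalar}
There is a constant $\eta>0$ with the following property. Let $t\geq t_0$, $\tau\ge\tau(t)$, $m=\gamma(t)$ and $M=m+\tau^{-1/2}$. If the logarithm of the density of $Y_{t_0}$ is $\eta\tau^{-1/2}$-Lipschitz, then at time $t$,
\begin{gather*}
G\ge cM(1-B^2),\qquad M^2\,\E(1-B^2)\le C\E G^2,\\
\E[G''^2-12mGG'^2+6m^2G^4]\ge cM^4\E G^2.
\end{gather*}
\end{proposition}

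These conclusions are stable under approximation, so we assume that $\gamma$ is a step function. By a time change on each step, we may take $\sigma=1$ in the evolution equations below. As in Section~\ref{sec:prelim}, $\gamma(1-B^2)\le G\le\beta(1-B^2)$, and all derivatives of $\log(1\pm B)$ are bounded. Hence so are all derivatives of $\log G$.

\subsection{Shape inequalities}
Let $\bar\rho$ solve the forward equation of $Y$ with $\bar\rho(t_0,\cdot)=1$. With $m$ denoting the current value of $\gamma$, set $r=\bar\rho e^{-m\Psi}$ and
\[
z=-\frac{G'}{2G},\qquad p=mB,\qquad k=z-p,\qquad y=p',\qquad j=k',\qquad s=-\frac{r'}r.
\]
Thus $z'=y+j$ and $y'=-2zy$. We also use $B$ as a coordinate, so that $\partial_B=G^{-1}\partial_x$ and $G_B=-2z$. Put $J=k_B=j/G$ and $U=G^{3/2}J$.

\begin{lemma}\label{lem:shape}
For $x\ge0$, we have $J\ge0$, $J_B\ge0$, $U_B\le0$, $s'\ge0$, $s''\le0$ and $s\le p$.
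\end{lemma}

\begin{proof}
Let $\LL=-\partial_u-\frac12\partial_x^2-p\partial_x$, which becomes $-\partial_u-\frac12G^2\partial_B^2$ in the coordinates $(u,B)$. Between jumps of $\gamma$ we have $\LL G=mG^2$, that is, $\partial_uG=G^2J$ at fixed $B$. Differentiating in $B$ gives
\begin{align*}
\LL J&=-4zJ'+(4z^2-2z')J,\\
\LL J_B&=-6zJ_B'+(12z^2-6z'-2j)J_B+12zJ(J+m),\\
\LL U_B&=-3zU_B'+(\tfrac32z^2-\tfrac32y-5j)U_B-3zJU.
\end{align*}
The coefficients are bounded, the unknowns grow at most exponentially in $x$, and $J_B$ and $U_B$ vanish at $x=0$. The maximum principle preserves $J\ge0$ backward in time. Then $z\ge0$ for $x\ge0$, so it also preserves $J_B\ge0$ and $U_B\le0$ there. At time $1$ we have $J=\beta-m$, and crossing a jump backward adds a positive constant to $J$. Since $G_B\le0$, both are consistent with the three inequalities.

Between jumps, $r$ solves the heat equation, so $\partial_us=\frac12s''-ss'$. With $\LL^+=\partial_u-\frac12\partial_x^2+s\partial_x$, we get
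\[
\LL^+s'=-s'^2,\qquad\LL^+s''=-3s's'',\qquad\LL^+(p-s)=-y(p-s)+2zy.
\]
Initially $s=p$, and a jump of size $h$ adds $hB$ to both $s$ and $p$. The function $B$ is odd, increasing, and concave for $x\ge0$. The last three inequalities thus follow from the maximum principle forward in time.
\end{proof}

For $x\ge0$, it follows that $p,k,y,j,s\ge0$ and that
\begin{equation}\label{shape2}
j'\le zj,\qquad yk\le pj.
\end{equation}
Indeed, the first inequality is $U_B\le0$, and the second is $k\le BJ$.

\subsection{A sum of squares}
We have $G''^2-12mGG'^2+6m^2G^4=G^2I_0$, where
\[
I_0=(4z^2-2y-2j)^2-48yz^2+6y^2.
\]
Write $[\varphi]=\int_0^\infty\varphi\bar\rho G^2\dd x$. Since $0\le(\log\bar\rho)'=p-s\le m$ and $z\ge mB$, the weight decays exponentially.

\begin{lemma}\label{lem:sos}
We have $[I_0]\ge c[z'^2]$.
\end{lemma}

\begin{proof}
Let $\mathcal D\varphi=\varphi'-(s+3p+4k)\varphi$. If $\varphi$ is bounded and $\varphi(0)=0$, then $[\mathcal D\varphi]=0$. We first show that $[N_i]\ge0$ for
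\begin{align*}
N_1&=j(\tfrac{11}{10}y+\tfrac43j)-j(\tfrac{11}{10}p+\tfrac43k)(s+2p+3k),\\
N_2&=s\big(y(11p+10k)+4pj-p(3p+4k)^2+p^3\big),\\
N_3&=3pkj-4sk^2(p+k).
\end{align*}
By \eqref{shape2} and $s\le p$, we have $N_1\ge\mathcal D(j(\frac{11}{10}p+\frac43k))$ and $N_3\ge\mathcal D(pk^2)$. For $N_2$, let $w=e^{m\Psi}G^2$, so that $w'=-(3p+4k)w$. Two integrations by parts give
\[
[N_2-sp^3]=\int_0^\infty r'(wp)''=\int_0^\infty r'''wp=[p(3ss'-s''-s^3)]\ge-[sp^3].
\]

Now let $\varphi=y(\frac{39}4p+\frac{17}2k)-\frac{21}4p^3-14p^2k-13pk^2-4k^3$ and $\omega=y+p^2+2pk$. Expanding with $p'=y$, $k'=j$ and $y'=-2(p+k)y$, we find
\[
I_0-\mathcal D\varphi=s\varphi+\tfrac14\omega^2+4j^2-j(\tfrac12y+2p^2+6pk+4k^2).
\]
Consequently,
\begin{align*}
I_0-\mathcal D\varphi-N_1-\tfrac23N_2-N_3
={}&(\tfrac12\omega-\tfrac85j)^2+\tfrac8{75}j^2+j\big(\tfrac95p^2-\tfrac{47}{30}sp+\tfrac16pk+\tfrac43sk\big)\\
&+s\big(\tfrac{29}{12}yp+\tfrac{11}6yk+\tfrac1{12}p^3+2p^2k+\tfrac53pk^2\big).
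\end{align*}
The last two terms are nonnegative because $0\le s\le p$. The first two sum to at least $c(\omega+j)^2\ge c(y+j)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scalar}]
\emph{Step 1. Bound the profile.}
Let $K=G(t,0)\ge m$. On $x\ge0$, the function $B$ dominates the solution of the backward heat equation with the same terminal data, because $BB'\ge0$. Hence $K\ge c\tau^{-1/2}$, and so $K\ge cM$.

We have $G=2\int_B^1z\dd B$, and $z$ is convex in $B$ with $z(0)=0$. So $G/(1-B^2)$, a weighted average of $z/B$ over $[B,1]$, is nondecreasing. Therefore
\[
K(1-B^2)\le G\le K,\qquad z_B(0)\le K,\qquad e^{K|x|}\le2(1-B^2)^{-1/2}.
\]
This proves the first assertion. By Lemma~\ref{lem:shape}, $G^{3/2}z_B=U+mG^{3/2}$ is nonincreasing for $x\ge0$. Hence $z'\le K^{5/2}G^{-1/2}$ and $(z^2)_B\le2K^{5/2}(G^{-1/2})_B$. It follows that
\begin{equation}\label{I0bound}
G|I_0|\le CK^5.
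\end{equation}
Next, integration by parts and Cauchy--Schwarz give
\[
\int_0^1G^2z_B\dd B=\frac49\int_0^1\big((G^{3/2})_B\big)^2\dd B\ge\frac49K^3,
\qquad\text{and so}\qquad\int_0^1G^3z_B^2\dd B\ge cK^5.
\]
Normalize $\bar\rho$ so that $\bar\rho(t,0)=1$. Then $1\le\bar\rho\le e^{K|x|}$, and Lemma~\ref{lem:sos} yields $[I_0]\ge cK^5$.

\emph{Step 2. Change the initial law.}
Write the density of $Y_u$ as $h\bar\rho$. The ratio $h$ solves $\partial_uh=\frac12h''-sh'$. Since $s'\ge0$, two solutions of the associated stochastic equation driven by the same noise do not move apart. Hence the Lipschitz constant of $\log h$ does not increase, and at time $t$ it is at most $C\eta K$.

Our assertions are homogeneous in $h$, so we take $h(t,0)=1$. For small $\eta$, the bound on $e^{K|x|}$ gives $\int_{-1}^1|h-1|\bar\rho\dd B\le C\eta$. Using $\mathrm dx=\mathrm dB/G$ and \eqref{I0bound}, we conclude that
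\[
cK\le\int h\bar\rho G^2\dd x\le CK,\qquad\int h\bar\rho(1-B^2)\dd x\le\frac CK,\qquad\int h\bar\rho G^2I_0\dd x\ge(c-C\eta)K^5.
\]
The two remaining assertions follow.
\end{proof}

\section{Reduction to walls}\label{sec:walls}

\subsection{A G\aa rding inequality}

\begin{lemma}\label{lem:garding}
Let $M\ge m\vee1$ and $\sM(x)=M+|x|$. If $\varrho>0$ has Gaussian tails and $|\nabla\log\varrho|\le C\sM$, then
\[
\int\varrho\,\mathcal I\ge M^4\int\varrho|\sD^2\Phi|^2-C\int\varrho\,\sM^6.
\]
\end{lemma}

\begin{proof}
Let $a_j$ be the norm of $\sM^{4-j}\sD^j\Phi$ in $L^2(\varrho)$. Integration by parts gives $a_j^2\le Ca_{j-1}(a_{j+1}+a_j)$ for $j=2,3$. Hence $a_2^2+a_3^2\le\eta a_4^2+C_\eta a_1^2$ for every $\eta>0$. In the middle term of $\mathcal I$, move one derivative off $\Phi_{ij}$ and use $|\sD\Phi|\le C$. The last term of $\mathcal I$ is nonnegative, so
\[
\int\varrho\,\mathcal I\ge a_4^2-C(a_3a_4+a_3^2)\ge a_2^2-Ca_1^2.\qedhere
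\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crude}]
The first bound is Lemma~\ref{lem:garding} with $\varrho=\rho_t$. For the second, let $Z=S^{1/2}\nabla\Phi$ and $b^2=\E|\sD^2Z|^2$. Then $|Z|\le C$ and $\E|\sD Z|^2\le Cn$. The same integration by parts gives
\[
\TT(S,\Delta,\Delta)=b^2-2m\sum_{i,j}\E\big[\Phi_{ij}\ip{\sD_iZ}{\sD_jZ}\big]\ge b^2-CM\big(b\sqrt n+Mn+\E[|X_t||\sD Z|^2]\big).
\]
Moving one derivative off $\sD Z$ and using the Gaussian tails of $X_t$, we bound the last expectation by $C(b+M\sqrt n)$. Young's inequality completes the proof.
\end{proof}

\subsection{Proof of the central estimate}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Call a quantity \emph{negligible} if it is $O(e^{-cL^2})$. This property survives multiplication by any power of $\tau$. Set
\[
t_0=1-\tau L^2,\qquad\eps=\sqrt\tau L^3,\qquad M_0=(\tau L)^{-1/2}.
\]
By Proposition~\ref{prop:apriori} and \eqref{gammabound}, $0<\gamma(t_0)\le CM_0$ and $\int_{t_0}^1\gamma=o(\eps)$. So any process with noise $W$ and drift $O(\gamma)$ moves by at most $\eps/4$ during $[t_0,1]$, except with negligible probability.

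\emph{Step 1. Compare with two spin values.}
For $e=\{k,l\}$, define the $2$-Lipschitz function
\[
\zeta_e=\tfrac12(\ell_k+\ell_l)-\max_{j\notin e}\ell_j.
\]
The difference $\Phi-\Phi^e$ solves a linear backward equation with drift $O(\gamma)$ and no source. Its terminal value is Lipschitz, and it is at most $Ce^{-\beta\zeta_e}$ where $\zeta_e\ge0$. Since $\beta\eps\ge L^3$, the difference is negligible on $[t_0,1]\times\{\zeta_e\ge\eps\}$. By the martingale property, so is each $\alpha_j$ with $j\notin e$. Interpolating with the bounds of Lemma~\ref{lem:derivatives}, we find that the first four derivatives of $\Phi-\Phi^e$ are negligible on $[t_0,t]\times\{\zeta_e\ge2\eps\}$.

Let $X^e$ be the local field associated with $\Phi^e$. Start $X$ and $X^e$ at time $t_0$ from the same point of $\{\zeta_e\ge3\eps\}$. They leave $\{\zeta_e\ge2\eps\}$ with negligible probability, and until then their drifts differ negligibly. By Girsanov's theorem and Pinsker's inequality, their laws at time $t$ are at negligible total variation distance.

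\emph{Step 2. Decompose the initial law.}
Define a partition of unity by
\[
\chi=\Big(1+\sum_e\exp\big(M_0(\zeta_e-4\eps)\big)\Big)^{-1},\qquad\chi_e=\chi\exp\big(M_0(\zeta_e-4\eps)\big).
\]
If $\kappa=2$, we simply take $\chi=0$ and $\chi_e=1$. The logarithms of these weights are $CM_0$-Lipschitz, and $M_0\eps=L^{5/2}$. So $\chi_e$ is negligible where $\zeta_e\le3\eps$. Likewise, $\chi$ is negligible unless $\max_e\zeta_e\le5\eps$, in which case three deficits are at most $10\eps$. Comparing $X_{t_0}$ with $X_a$ and applying Corollary~\ref{cor:junction}, we get
\begin{equation}\label{chismall}
\E\chi(X_{t_0})\le\tau^{1+c}.
\end{equation}

Let $\hat\rho(x)=\rho_{t_0}(x)+e^{-L^2-|x|}$. The added mass is negligible. By Lemma~\ref{lem:density}(d), $|x|\rho_{t_0}\le CL\hat\rho$, and so Lemma~\ref{lem:density}(a) shows that $\log\hat\rho$ is $CM_0$-Lipschitz. Let $\E_e$ denote integration with respect to the law of $X^e$ started at time $t_0$ from the finite measure $\chi_e\hat\rho\dd x$.

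Let $\mathcal Q[\Phi]$ be any of the quantities $\mathcal I$, $|\sD^2\Phi|^2$, $\tr(H\Delta H)$, $H$ or $V$ at time $t$. Step 1 and Lemma~\ref{lem:derivatives} give
\begin{equation}\label{decomp}
\E\mathcal Q[\Phi]=\E\big[\chi(X_{t_0})\mathcal Q[\Phi]\big]+\sum_e\E_e\mathcal Q[\Phi^e]+O(e^{-cL^2}).
\end{equation}

\emph{Step 3. Identify the scalar problems.}
For $e=\{k,l\}$, put $\nu_e=(v_k-v_l)/2$ and $\bar v=(v_k+v_l)/2$. Direct substitution shows that
\[
\Phi^e(u,x)=\frac{\ell_k(x)+\ell_l(x)}2+\frac12\int_u^1\gamma\ip{\dot A\bar v}{\bar v}
+\Psi\Big(u,\frac{\ell_k(x)-\ell_l(x)}2+\int_u^1\gamma\ip{\dot A\bar v}{\nu_e}\Big),
\]
where $\Psi$ solves \eqref{scalarpde} with $\sigma=\ip{\dot A\nu_e}{\nu_e}$. Along $X^e$, the second argument of $\Psi$ is the diffusion $Y$ of Section~\ref{sec:scalar}. Its initial density is a marginal of $\chi_e\hat\rho$, so its logarithm has Lipschitz constant at most $CM_0=o(\tau^{-1/2})$. Thus Proposition~\ref{prop:scalar} applies.

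Write $\sigma_e=\ip{\Delta\nu_e}{\nu_e}$ and $w_e=\E_eG^2$. For $\Phi^e$ we have
\[
H=G\nu_e\nu_e^\sT,\qquad V=(1-B^2)\nu_e\nu_e^\sT,\qquad\mathcal I=\sigma_e^4G^2I_0.
\]

\emph{Step 4. Sum over the walls.}
Let $g_0=\E[\chi(X_{t_0})|\sD^2\Phi|^2]$. By \eqref{decomp},
\[
g\le g_0+\sum_e\sigma_e^2w_e+o(1),\qquad\sum_e\sigma_ew_e\le Cn+o(1).
\]
By Lemma~\ref{lem:density}(a), we may apply Lemma~\ref{lem:garding} to the density of $X_t$ under $\chi(X_{t_0})\dd\P$. By \eqref{chismall} and the Gaussian tails of $X_t$, the error term in that lemma is $O(M^6\tau^{1+c})=o(M^4)$. Together with Proposition~\ref{prop:scalar}, this gives
\[
\E\mathcal I\ge M^4\Big(g_0+c\sum_e\sigma_e^4w_e-o(1)\Big).
\]
Since $\sigma^4\ge\theta^2\sigma^2-\theta^3\sigma$ for all $\sigma\ge0$, we obtain \eqref{key1}. In the same way,
\begin{align*}
M^2\,\E\ip\Delta V&\le CM^2\tau^{1+c}+C\sum_e\sigma_ew_e\le Cn+o(1),\\
\E\tr H&\ge cM\sum_e|\nu_e|^2\,\E_e(1-B^2)-O(e^{-cL^2})\ge cM\big(\E\tr V-C\tau^{1+c}\big).
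\end{align*}
These are \eqref{key2} and \eqref{key3}.
\end{proof}

\appendix
\section{The unconstrained Potts spin glass}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
Here $\xi$ is strongly convex and $\Sigma$ is affinely independent. So it suffices to show that every maximizer $d$ of $F$ satisfies $\min_kd_k\ge\delta$, for some $\delta>0$ depending only on $\kappa$.

For this model, $|\dot A|\le2$, and the Taylor remainder in \eqref{variance} equals $|Q-P(q)|^2\ge(1-q)^2/\kappa$. Hence the proofs of Proposition~\ref{prop:apriori}(a) and of \eqref{lambdabound} give constants depending only on $\kappa$, for every vector of positive proportions. The same is true of all constants below.

Let $\bar d=(1/\kappa,\dots,1/\kappa)$ and $d'=d+\eps(\bar d-d)$ with $0<\eps<1/\beta$. Take a Parisi pair $(\pi,\lambda)$ for $d'$, normalized by $\ip\lambda{d'}=0$. Apply Guerra's interpolation, as in \cite[App.~E]{BS}, with this pair and with configurations of proportions $d$. The derivative along the interpolation is $\frac{\beta^2}2|R_{1,1}-Q_{d'}|^2$ minus a nonnegative term, where $R_{1,1}$ is the self-overlap. Hence, by \eqref{parisi} at $d'$,
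\[
F(d)\le F(d')+\beta\ip\lambda{d'-d}+\tfrac{\beta^2}2|d'-d|^2.
\]
Since $F(d')\le F(d)$, it follows that $\ip\lambda{\bar d}=(1-\eps)\ip\lambda{\bar d-d}\ge-1$. Together with \eqref{lambdabound}, this gives $|\lambda|\le C$.

By \eqref{gammabound}, we now have $|X_1+\lambda-W_1|\le C$, and the coordinates of $W_1$ are independent with variances $2d_k'$. Relabel the colors so that $d_1'\ge\dots\ge d_\kappa'$, and fix $j<\kappa$. Suppose the first $j$ coordinates of $W_1$ are below $-2C$ and the next is positive. Then the largest $\ell_k(X_1)$ has index $k>j$, and $\alpha_k(1,X_1)\ge1/\kappa$ for that index. Since $\E\alpha=d'$, we conclude that
\[
\kappa d_{j+1}'\ge\sum_{k>j}d_k'\ge ce^{-C/d_j'}.
\]
Starting from $d_1'\ge1/\kappa$, induction gives $d_\kappa'\ge\delta$. Let $\eps\to0$ to complete the proof.
\end{proof}

\end{document}
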